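\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hF}{\widehat F}
\newcommand{\tm}{\widetilde m}
\newcommand{\eps}{\varepsilon}

\title[Center foliations without compactness]
{Absolute continuity and rigidity of center foliations without compactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study accessible volume-preserving partially hyperbolic diffeomorphisms with a
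one-dimensional center foliation. If the center exponent vanishes, the disintegration of volume
along this foliation is either atomic or Lebesgue, whatever the leaves and the dynamics on them.
On $3$-manifolds whose fundamental group is not virtually solvable, the dichotomy holds for every
dynamically coherent diffeomorphism, and in the Lebesgue case an iterate is the time-one map of a
smooth Anosov flow. This smoothness fails near the geodesic flow of every hyperbolic manifold of
dimension at least three.
\end{abstract}

\maketitle

\section{Introduction}

A foliation of a closed manifold $M$ splits the volume $m$ into conditional measures on the leaves,
each defined up to a constant factor. The disintegration is \emph{atomic} if almost all of these
measures are sums of point masses, and \emph{Lebesgue} if almost all are equivalent to the
Riemannian volume of the leaf. For a general foliation, neither needs to be the case.

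Avila, Viana, and Wilkinson~\cite{AVW1} found that these are the only two possibilities for the
center foliation of a volume-preserving perturbation $f$ of the time-one map of the geodesic flow of a
negatively curved surface. They also showed that in the Lebesgue case $f$ is the time-one map of a
smooth flow. In \cite{AVW2} they extended the dichotomy to accessible diffeomorphisms with
one-dimensional center that either fix every center leaf or are fibered by compact center leaves,
with smooth rigidity in dimension three. In these classes the iterates of a center arc have bounded
length. Here we remove that restriction, and we show that smooth rigidity does not extend to geodesic
flows in higher dimension.

\subsection{The dichotomy and its rigid side}

Throughout, $M$ is closed and connected and $m$ is a smooth probability volume. For $n\in\ZZ$, let
$G_n$ be the largest length of the image under $f^n$ of a center arc of length one. Other
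definitions are recalled in Section~\ref{s.prelim}.

\begin{main}\label{t.A}
Let $f:M\to M$ be a $C^2$, volume-preserving, accessible, dynamically coherent partially hyperbolic
diffeomorphism with $\dim E^c=1$. Assume one of the following:
\begin{itemize}
\item[(a)] the center Lyapunov exponent of $m$ is zero;
\item[(b)] $\limsup_{|n|\to\infty}|n|^{-1}\log G_n\le0$;
\item[(c)] the center leaves are the orbits of an expansive flow.
\end{itemize}
Then the disintegration of $m$ along the center foliation is either atomic or Lebesgue.

In the Lebesgue case the center exponent is zero, and the conditional measures extend to a family
defined on all center leaves, with positive and continuously varying densities. Up to constant
factors, this family is preserved by $f$ and by all stable and unstable holonomies.
\end{main}

There is no restriction on the dimension of $M$. Under (a), nothing is assumed about the center
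leaves or about the action of $f$ on them. Some hypothesis like (a)--(c) is needed: there are
open sets of conservative Anosov diffeomorphisms of the $3$-torus whose center disintegration is
neither atomic nor Lebesgue \cite{Go,Va,VY}.

In dimension three we can pass from a neighborhood of the geodesic flow to all dynamically coherent
systems on all non-solvable manifolds, with no assumption on the exponent.

\begin{main}\label{t.B}
Let $M$ be a closed $3$-manifold whose fundamental group is not virtually solvable. Let
$f:M\to M$ be any $C^\infty$, volume-preserving, dynamically coherent partially hyperbolic
diffeomorphism. Then either
\begin{enumerate}
\item $m$ has atomic disintegration along the center foliation, or
\item some iterate of $f$ is the time-one map of an $m$-preserving $C^\infty$ Anosov flow.
\end{enumerate}
\end{main}

The iterate cannot be avoided, as one sees by composing a time-one map with a symmetry of finite
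order. Theorem~\ref{t.B} uses the classification in the preprint of Fenley and Potrie~\cite{FP}, which
tells us that the center foliation is homeomorphic to the orbit foliation of an Anosov flow.
That preprint is used nowhere else. The classification does not say that an iterate of $f$ fixes
the center leaves, so it does not reduce the theorem to \cite{AVW2}; see
\cite{BGP,BFP} for examples in which no iterate is homotopic to the identity, and for the open
questions about their coherence.

It is natural to expect the theorem of \cite{AVW1} to hold for geodesic flows in every dimension.
Damjanovi\'c, Wilkinson, and Xu~\cite{DWX} did obtain a smooth flow, for locally symmetric
manifolds, under the stronger assumption that the centralizer of $f$ is not virtually trivial.
Lebesgue disintegration alone turns out to be insufficient.

\begin{main}\label{t.C}
Let $\varphi_t$ be the geodesic flow of a closed, negatively curved, locally symmetric manifold of
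dimension at least $3$. Every $C^\infty$ neighborhood of $\varphi_1$ contains a
volume-preserving diffeomorphism $f$ such that $m$ has Lebesgue disintegration along the center
foliation of $f$, but no iterate $f^k$, $k\ge1$, is the time-one map of a $C^1$ flow.
\end{main}

These maps embed in continuous flows. They also provide examples of the kind asked for by
Crovisier and Poletti \cite[Question~3]{CP}.

Two questions are left open. The invariant family in Theorem~\ref{t.A} is an affine structure on the
center leaves, and in higher dimension we do not know whether it always comes from an invariant
metric on $E^c$. We also say nothing about incoherent diffeomorphisms, which may have no center foliation.

\subsection{Lyapunov exponents and the invariance principle}

The proofs in \cite{AVW1,AVW2} turn the center leaves into the fibers of a circle bundle and apply
the invariance principle of \cite{AV,ASV}: when the exponents vanish, conditional measures are
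invariant under holonomy. Crovisier and Poletti~\cite{CP} extended this principle to
diffeomorphisms that act quasi-isometrically on center leaves; see also Ledrappier~\cite{Le}.
They point out that an example of Tahzibi and Zhang~\cite{TZ}, with zero exponent and atomic
disintegration, prevents their result from holding without such a hypothesis.

We get around this by assuming from the outset that there are no atoms. In place of the length of
a center arc we follow its conditional mass. Under any of (a)--(c) the mass is rescaled by a
cocycle of mean zero, and so it returns near its initial value infinitely often
(Section~\ref{s.entropy}). At those times the length is bounded too. Lusin's theorem then yields
invariance almost everywhere, by an argument in the spirit of the product lemma of Einsiedler and
Katok~\cite{EK}. To pass to every point we cannot quote \cite{ASV}, because our holonomies are only
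locally defined. We prove a local substitute with the juliennes of Pugh and Shub~\cite{PS}, as
developed in \cite{BW10,HHU,ASV}. Both steps are in Section~\ref{s.invariance}.

Section~\ref{s.continuous} concludes the proof of Theorem~\ref{t.A} with the homogeneity argument
of \cite{AVW1}. In Section~\ref{s.three} we show that Lebesgue disintegration in dimension three
forces an iterate to fix the center leaves. Section~\ref{s.higher} constructs the examples of
Theorem~\ref{t.C}, which are inspired by de la Llave's non-smooth conjugacies~\cite{dlL}.

\section{Preliminaries}\label{s.prelim}

\subsection{Partially hyperbolic diffeomorphisms}

A diffeomorphism $f$ is \emph{partially hyperbolic} with one-dimensional center if $Df$ preserves a
splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero bundles, with $\dim E^c=1$, and for some
Riemannian metric the function $a(x)=\|Df\mid E^c_x\|$ satisfies
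$$
\|Df\mid E^s_x\|<\min\{1,a(x)\}\le\max\{1,a(x)\}<\|(Df\mid E^u_x)^{-1}\|^{-1}.
$$
By \cite{Gou} this agrees with the definition that allows an iterate. For $C^2$ maps the bundles are
H\"older continuous. The bundles $E^s$ and $E^u$ are tangent to foliations $\cW^s$ and $\cW^u$.
We call $f$ \emph{dynamically coherent} if it preserves foliations $\cW^{cs}$ and $\cW^{cu}$ tangent
to $E^c\oplus E^s$ and $E^c\oplus E^u$. Their intersection is the \emph{center foliation} $\cW^c$.
We write $\cW^*(x,r)$ for the ball of radius $r$ in the leaf $\cW^*(x)$, and $d^*$ for the leaf distance.

We call $f$ \emph{accessible} if any two points are joined by a path with finitely many legs, each
inside a stable or unstable leaf. In the setting of Theorem~\ref{t.A} this makes $m$ ergodic
\cite{BW10,HHU}. The \emph{center exponent} is $\int\log a\,dm$.

Accessibility passes to iterates. It also passes to connected finite regular covers. Indeed, the
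finitely many accessibility classes upstairs are permuted transitively by the deck group; by Baire's
theorem one of them has interior, so all are open. The hypotheses and conclusions of
Theorem~\ref{t.A} are unaffected by these operations. \emph{We therefore assume that $E^c$ is
oriented and that $f$ preserves the orientation.}

Let $\theta_t$ be the unit speed flow along $\cW^c$. We parametrize the center leaf of $x$ by
$t\mapsto\theta_tx$, and define increasing diffeomorphisms $f^n_x:\RR\to\RR$ by
$f^n(\theta_tx)=\theta_{f^n_x(t)}(f^nx)$. Let $L>1$ bound the norms of $Df$ and $Df^{-1}$.

\subsection{Local structure}

We use the following standard facts, valid for suitable $\delta_0>0$ and $C_0\geq1$.

\smallskip\noindent\emph{Product structure.} If $d(p,q)\le\delta_0$, there is a unique short path
from $p$ to $q$ made of a center, a stable and an unstable leg, in this order. We call it the
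$csu$-path. Its legs have length at most $C_0d(p,q)$. If also $d(fp,fq)\le\delta_0$, its image is the
$csu$-path from $fp$ to $fq$. The same holds for $cus$-paths.

\smallskip\noindent\emph{Holonomies.} For $*\in\{s,u\}$ and $y\in\cW^*(x,\delta_0)$, the
$*$-holonomy is the map $H_{x,y}:[-\delta_0,\delta_0]\to\RR$ determined by $H_{x,y}(0)=0$ and
$\theta_{H_{x,y}(t)}y\in\cW^*_\loc(\theta_tx)$. Since the center is one-dimensional, $H_{x,y}$ is
$C^1$ and depends continuously on $(x,y)$ in the $C^1$ topology \cite{PSW,BW10}. Decreasing
$\delta_0$, we assume $0.9<H'_{x,y}<1.1$.

\smallskip\noindent\emph{Strips.} A \emph{$u$-strip} over a center arc $J$ is a continuous choice
of points $p'\in\cW^u(p)$, $p\in J$, such that $p'$ moves along a center leaf. Its \emph{width} at
$p$ is $d^u(p,p')$. A width that vanishes at one point vanishes everywhere. Over arcs of bounded
length, any small enough displacement at one point extends to a uniformly thin strip. As the width
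tends to zero, so does the difference between the lengths of the two sides. We define $s$-strips in the same way.

\smallskip\noindent\emph{Absolute continuity} \cite{BP,BW10}. For measurable sets $X$ in a small
ball around $x$, with uniform constants,
\begin{equation}\label{e.fubini}
m(X)\asymp\int_{\cW^{cs}_\loc(x)}\!\!\vol^u(X\cap\cW^u_\loc(z))\,dz
\asymp\int_{\cW^{cu}_\loc(x)}\!\!\vol^s(X\cap\cW^s_\loc(w))\,dw .
\end{equation}
With $J^u=|\det Df\mid E^u|$, the conditional measure of $m$ on $\cW^u(x)$ has the continuous density
\begin{equation}\label{e.udensity}
y\mapsto\prod_{n\ge1}J^u(f^{-n}x)/J^u(f^{-n}y),
\end{equation}
and there is a symmetric formula on stable leaves.

\section{Disintegration of measure and center entropy}\label{s.entropy}

\subsection{Conditional measures on center leaves}

Cover $M$ by finitely many flow boxes. Each is the homeomorphic image of $D\times(-\eps,\eps)$
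under $\Phi(z,t)=\theta_tz$, where $D$ is a transverse open disk and $\eps\le1$. The map
$\Phi:D\times\RR\to M$ is a local homeomorphism, so $m$ pulls back to a Radon measure $\tm$ on
$D\times\RR$. Disintegrate it along vertical lines, $\tm=\int\tm_z\,d\omega(z)$. For $x=\theta_tz$
in the box, let $\mu_x$ be the translate $\tm_z(t+\cdot)$, normalized by $\mu_x[-1,1]=1$.
By uniqueness of disintegrations, this defines a Radon measure $\mu_x$ on $\RR$ for almost every $x$,
independently of the box. It has the following properties.
\begin{itemize}
\item[(M1)] A set $Z$ has full volume if and only if, for almost every $x$, one has $\theta_tx\in Z$
for $\mu_x$-almost every $t$.
\item[(M2)] For almost every $x$ and $\mu_x$-almost every $t$, the measure $\mu_{\theta_tx}$ is
proportional to $\mu_x(t+\cdot)$.
\item[(M3)] For almost every $x$ and every $n\in\ZZ$,
$$
(f^n_x)_*\mu_x=c_n(x)\,\mu_{f^nx},\quad\text{where}\quad c_n(x)=\mu_x\big((f^n_x)^{-1}[-1,1]\big).
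$$
\end{itemize}
The set where $\mu_x(\{0\})>0$ is $f$-invariant. By ergodicity, (M1) and (M2), either the
disintegration is atomic or almost every $\mu_x$ has no atoms.

The next estimate is a version of the growth bound for leafwise measures in \cite{EL}.

\begin{lemma}\label{l.growth}
There is $C>0$ such that, for all $0<r\le1\le R$,
$$
\int\frac{\mu_x[-R,R]}{\mu_x[-r,r]}\,dm(x)\le C\,\frac Rr.
$$
\end{lemma}

\begin{proof}
It suffices to integrate over one box. On an interval of length at most $r$, the function
$t\mapsto1/\tm_z[t-r,t+r]$ has $\tm_z$-integral at most $1$. Hence the integral over the box is at most
$$
\frac3r\int\tm_z[-R-1,R+1]\,d\omega(z)=\frac3r\,\tm(D\times[-R-1,R+1]).
$$
Now $\Phi$ is injective on $D\times(t-\eps,t+\eps)$ for every $t$, so each of these sets has
$\tm$-measure at most $1$.
\end{proof}

\subsection{Center entropy}

The functions $c_n$ form a multiplicative cocycle over $f$. Since
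$\mu_x[-1/L,1/L]\le c_1(x)\le\mu_x[-L,L]$, Lemma~\ref{l.growth} shows that $\log c_1$ is integrable.
Define the \emph{center entropy} by
$$
h^c=-\int\log c_1\,dm .
$$
It changes sign when $f$ is replaced by $f^{-1}$.

\begin{proposition}\label{p.entropy}
Each of the hypotheses (a), (b) and (c) implies $h^c=0$.
\end{proposition}

\begin{proof}
Assume (b). We have $c_n(x)\le\mu_x[-G_{-n}-1,G_{-n}+1]$. By Jensen's inequality and
Lemma~\ref{l.growth}, $-nh^c\le\log(C(G_{-n}+1))$ for every $n\in\ZZ$. So $h^c=0$.
Lemma~\ref{l.expansive} below shows that (c) implies (b).

Assume (a) and suppose that $h^c\ne0$, say $h^c>0$. Fix $0<\eps<h^c/4$. Choose $\delta\le1$ such that
$\log a$ varies by less than $\eps$ on center arcs of length $\delta$. For almost every $x$ there
is $K$ such that $\|Df^k\mid E^c_x\|\le Ke^{\eps k}$ for all $k\ge0$. Put
$r_n=\delta K^{-1}e^{-2\eps n}$. By induction on $k\le n$, the interval $f^k_x[-r_n,r_n]$ is contained
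in $[-\delta,\delta]$. So for large $n$,
$$
\mu_x[-r_n,r_n]\le c_n(x)\le e^{-nh^c/2}=o(r_n).
$$
But any Radon measure $\mu$ on $\RR$ satisfies $\liminf_{r\to0}\mu[t-r,t+r]/r>0$ at $\mu$-almost
every $t$. By (M1) and (M2) this is a contradiction.
\end{proof}

\subsection{Expansive center foliations}

Expansivity \cite{BoWa} does not depend on the parametrization of the flow. So (c) provides
$\delta>0$ such that every $u$-strip or $s$-strip of width at most $\delta$ over a complete center
orbit has width zero. By compactness there is $T>0$ with the following property.
\begin{itemize}
\item[(E)] If a strip over a center arc has width at most $\delta$, then its width is at most
$\delta/L$ at all points at distance at least $T$ from both ends of the arc.
\end{itemize}

\begin{lemma}\label{l.expansive}
Hypothesis (c) implies (b).
\end{lemma}

\begin{proof}
By symmetry it is enough to treat $n\to+\infty$. Suppose that $G_n/\beta^n$ is unbounded for
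some $\beta>1$. Then there are arbitrarily large $N$ such that $G_i\le\beta^{i-N}G_N$ for all
$0\le i\le N$. Fix $k$ so large that $2(T+1)\beta^{1-k}/(\beta-1)<1$. There is $\eta>0$ such that every center
arc of length at most $G_k$ carries a $u$-strip whose widths lie in $[\eta,\delta]$.

Take $N>k$ as above and a unit arc $I$ such that $f^N(I)$ has length $G_N$. Let $J_0=f^k(I)$ and
$n=N-k$. Obtain $J_{j+1}$ from $J_j$ by removing an arc of length $T$ from each end and then
applying $f$. The removed arcs cover a part of $f^n(J_0)$ of length at most
$$
2(T+1)\sum_{i=1}^nG_i\le2(T+1)\frac{\beta^{1-k}}{\beta-1}\,G_N<G_N .
$$
Hence $J_n$ is not empty.

Now iterate a $u$-strip over $J_0$ with widths in $[\eta,\delta]$. By (E) and induction, its $j$-th
image has width at most $\delta$ over $J_j$. But the widths of the $n$-th image are at least $\eta$
times a factor that grows exponentially with $n$. For large $N$ this is absurd.
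\end{proof}

\section{An invariance principle without compactness}\label{s.invariance}

In this section and the next we assume that \emph{$h^c=0$ and almost every $\mu_x$ has no atoms.}
Let $F_x$ be the distribution function of $\mu_x$ with $F_x(0)=0$. It is continuous and
nondecreasing. For almost every $x$ we have $F_x(t)\ne0$ for all $t\ne0$, because the gaps in the
support of a measure have countably many endpoints. Property (M3) becomes
\begin{equation}\label{e.equiv}
F_x(t)=c_n(x)\,F_{f^nx}(f^n_x(t)).
\end{equation}

\subsection{Invariance almost everywhere}

We use Atkinson's theorem~\cite{At}. Let $g$ be an ergodic automorphism of a probability space,
let $\phi$ be integrable with mean zero, let $A$ have positive measure and let $\eps>0$. Then for almost
every $x\in A$ there are infinitely many $n\ge1$ with $g^nx\in A$ and
$|\sum_{i<n}\phi(g^ix)|<\eps$.

\begin{proposition}\label{p.ae}
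Let $r_1=\delta_0/4$. There is a full volume set $Z$ with the following property. If $*\in\{s,u\}$,
$x,y\in Z$ and $y\in\cW^*(x,r_1)$, then $F_y\circ H_{x,y}$ is a positive multiple of $F_x$ on
$[-r_1,r_1]$.
\end{proposition}

\begin{proof}
We treat $*=u$; the other case follows by reversing time. Let $I_x$ be the open interval of those
$t$ with $\inf F_x<F_x(t)<\sup F_x$. It contains $0$. We claim that for almost every $x$ and
$\vol^u$-almost every $y\in\cW^u(x,\delta_0)$ there is $\kappa>0$ such that
\begin{equation}\label{e.good}
F_y(H_{x,y}(t))=\kappa F_x(t)\quad\text{for all }t\in I_x\cap[-\delta_0,\delta_0].
\end{equation}

Let $\xi$ be a measurable partition subordinate to $\cW^u$ such that the partitions $f^{-n}\xi$
increase to the partition into points, and the atoms $(f^k\xi)(x)$, $k\geq0$, exhaust $\cW^u(x)$ for
almost every $x$ \cite{LS,LY}. Each $f^k\xi$ has the same properties as $\xi$. So it is enough to prove
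\eqref{e.good} for almost every $y\in\xi(x)\cap\cW^u(x,\delta_0)$.

By Lusin's theorem, $x\mapsto F_x$ is continuous, for locally uniform convergence, on a compact
set $K$ of measure as close to $1$ as we like. By the martingale theorem and Egorov's theorem, there is
$K'\subset K$, of nearly the same measure, such that the conditional measure of $K$ in the atom
$(f^{-n}\xi)(x)$ tends to $1$ uniformly for $x\in K'$.

Apply Atkinson's theorem to $f^{-1}$, to $\log c_{-1}$, and to the intersections of $K'$ with the
members of a countable basis. For almost every $x\in K'$ we find $n_j\to\infty$ such that
$$
x_j=f^{-n_j}x\in K',\qquad x_j\to x,\qquad c_{-n_j}(x)\to1 .
$$
The map $f^{-n_j}$ takes $\xi(x)$ to $(f^{-n_j}\xi)(x_j)$ and respects conditional measures. After
passing to a subsequence, the Borel--Cantelli lemma shows that almost every $y\in\xi(x)$ satisfies
$y_j=f^{-n_j}y\in K$ for all large $j$. Since $y_j\to x$ as well, both $F_{x_j}$ and $F_{y_j}$
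converge to $F_x$ locally uniformly.

Fix $t\in I_x\cap[-\delta_0,\delta_0]$, and put $t_j=f_x^{-n_j}(t)$ and
$t'_j=f_y^{-n_j}(H_{x,y}(t))$. By \eqref{e.equiv},
$$
F_{x_j}(t_j)=F_x(t)/c_{-n_j}(x)\to F_x(t).
$$
Since $t\in I_x$, there is $R$ with $F_x(-R)<F_x(t)<F_x(R)$. Hence $|t_j|<R$ for large $j$. The arcs
from $x_j$ to $\theta_{t_j}x_j$ and from $y_j$ to $\theta_{t'_j}y_j$ are the two sides of a $u$-strip whose
width tends to zero. So $t'_j-t_j\to0$, and therefore
$$
F_y(H_{x,y}(t))/c_{-n_j}(y)=F_{y_j}(t'_j)\to F_x(t).
$$
Taking one $t\ne0$ shows that $c_{-n_j}(y)$ converges to some $\kappa\in(0,\infty)$. This proves \eqref{e.good}.

By Fubini's theorem on unstable plaques, for almost every $x$ and almost every $y$ the claim holds for
both $(x,y)$ and $(y,x)$. Then $F_y\circ H_{x,y}=\kappa F_x$ on all of $[-2r_1,2r_1]$. Indeed, the
equality holds on the closure of the union of $I_x$ and $H_{x,y}^{-1}(I_y)$, and beyond this interval both
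sides are constant. Let $Z$ be the set of $x$ for which this holds with almost every
$y\in\cW^u(x,\delta_0)$. Two points of $Z$ at unstable distance at most $r_1$ can be compared through a
common $y$, and the proposition follows.
\end{proof}

\subsection{Transporting density points}

The following lemma is a local form of the julienne argument in \cite{PS,BW10,HHU,ASV}. It does not involve the
measures $\mu_x$. In its statement, local leaves have radius $r_1$.

\begin{lemma}\label{l.density}
There is $\delta_1>0$ with the following property. Let $y\in\cW^s(x,\delta_1)$, let $Z$ be a Borel set of full
volume, let $A$ be a Borel set with Lebesgue density $1$ at $x$, and let $\eps>0$. Consider all sequences
$q_0,q_1,q_2,q_3$ in $Z$ such that $q_0\in A$, $q_0,q_1\in B(x,\eps)$, $q_2,q_3\in B(y,\eps)$, and
$$
q_1\in\cW^u_\loc(q_0),\qquad q_2\in\cW^s_\loc(q_1),\qquad q_3\in\cW^u_\loc(q_2).
$$
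Then the set of their endpoints $q_3$ has density $1$ at $y$. The same holds with $s$ and $u$ exchanged.
\end{lemma}

\begin{proof}
\emph{Scales.} Choose continuous functions $\nu$ and $\sigma$ with
$$
\|Df\mid E^s\|<\nu<\min\{1,a\},\qquad \nu/a<\sigma<\min\{1,1/a\}.
$$
Let $\lambda<1$ be an upper bound for $\nu$, $\sigma$, $\sigma a$ and $\nu/(\sigma a)$. Write $\nu_n$,
$\sigma_n$ and $a_n$ for the products of these functions over $x,\dots,f^{n-1}x$. Fix $\delta<\delta_0/2$ so
small that, within distance $\delta$ of any point $p$, the derivative of $f$ has norm at most
$\nu(p)$ on $E^s$ and expands $E^u$ by at least $a(p)$. Take $\delta_1$ much smaller than
$\min\{\delta,r_1\}/C_0$.

Below, $K\ge1$ is a parameter. Constants may depend on $K$, and $n$ is large in terms of $K$.
Let $d_s$, $d_u$ and $d$ be the dimensions of $E^s$, $E^u$ and $M$.

We have $\sigma_na_k\le\lambda^n$ for $k\le n$, and $a$ is H\"older. Induction on $k$ gives
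\begin{equation}\label{e.distortion}
a_k/2\le(f^k_x)'(t)\le2a_k\quad\text{for }|t|\le K\sigma_n\text{ and }0\le k\le n.
\end{equation}
Define the unstable juliennes $J^K_n(z)=f^{-n}\big(\cW^u(f^nz,K\nu_n)\big)$. For $q\in B(x,2\delta_1)$,
denote the vertices of the $csu$-path and of the $cus$-path from $x$ to $q$ by
$$
x,\ \theta_{t(q)}x,\ z(q),\ q\qquad\text{and}\qquad x,\ \theta_{t'(q)}x,\ w(q),\ q.
$$
Consider the following subsets of $B(x,2\delta_1)$:
\begin{align*}
U^K_n&=\{q:\ |t(q)|\le K\sigma_n,\ q\in J^K_n(z(q))\},\\
V^K_n&=\{q:\ |t'(q)|\le K\sigma_n,\ w(q)\in J^K_n(\theta_{t'(q)}x)\}.
\end{align*}
For $q$ in either set, estimating the three legs separately gives
$$
d(f^kq,f^kx)\le2C_0\delta_1\lambda^k+O(\lambda^n)<\delta\quad\text{for }0\le k\le n .
$$
The same bound holds at all points of the juliennes that occur in these definitions. Hence these
juliennes have radius at most $K\nu_n/a_n\le K\sigma_n$. Since $J^u$ is H\"older, their volumes are all
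comparable to $v_n=\nu_n^{d_u}/|\det Df^n\mid E^u_x|$.

\smallskip\noindent\emph{Changing the order of the legs.} We claim that $U^K_n\subset V^{K'}_n$ and
$V^K_n\subset U^{K'}_n$ for $K'=C_0(K+1)$. Let $q\in U^K_n$ and $t=t(q)$. Then
$d(f^nq,f^n\theta_tx)\le(K+1)\nu_n$. So the $cus$-path from $f^n\theta_tx$ to $f^nq$ has legs of
length at most $K'\nu_n$. Because the two orbits stay close, this path is the image under $f^n$ of the path with vertices
$\theta_tx$, $\theta_{t'(q)}x$, $w(q)$, $q$. Thus $w(q)\in J^{K'}_n(\theta_{t'(q)}x)$. Moreover
$\nu_n=o(\sigma_na_n)$, so \eqref{e.distortion} gives $|t'(q)-t|\le\sigma_n$. This proves the first
inclusion, and the second is proved in the same way.

For $p\in\{x,y\}$, say that a set $X$ is \emph{full at $p$} if, for every $K$,
$$
m\big(U^K_n\cap B(p,K\sigma_n)\setminus X\big)=o(v_n\sigma_n^{d_s+1}).
$$
By the claim, we may equally use $V^K_n$ here. Let $S^*(X)$ be the set of points whose local
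$*$-leaf meets $X$. If $X$ is analytic then so is $S^*(X)$, so all sets below are measurable.
We prove three implications, each from \eqref{e.fubini}.

\smallskip\noindent(i) \emph{If $X$ has density $1$ at $p$, then $S^u(X)$ is full at $p$.}
For $q\in B(p,K\sigma_n)$, the point $z(q)$ lies in $\cW^{cs}(p,C\sigma_n)$ for some constant $C$. Let $E_n$ be the set of $z$ in
this disk such that $\cW^u(z,\sigma_n)$ misses $X$. Then $\sigma_n^{d_u}\vol^{cs}(E_n)=o(\sigma_n^d)$. The
points of $U^K_n\cap B(p,K\sigma_n)$ outside $S^u(X)$ lie in juliennes based on $E_n$. So they have
measure $O(v_n\vol^{cs}(E_n))=o(v_n\sigma_n^{d_s+1})$.

\smallskip\noindent(ii) \emph{If $X$ is full at $x$, then $S^s(X)$ is full at $y$.}
Let $E_n$ be the set of $w\in\bigcup_{|t|\le K\sigma_n}J^K_n(\theta_tx)$ such that $\cW^s(w,\sigma_n)$
misses $X$. These stable disks lie in $V^K_n\cap B(x,3K\sigma_n)\setminus X$. Hence
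$\sigma_n^{d_s}\vol^{cu}(E_n)=o(v_n\sigma_n^{d_s+1})$. Every point $q\in V^K_n\cap B(y,K\sigma_n)$
outside $S^s(X)$ has $w(q)\in E_n$. These points have measure $O(\sigma_n^{d_s}\vol^{cu}(E_n))$.

\smallskip\noindent(iii) \emph{If $X$ is full at $y$, then $S^u(X)$ has density $1$ at $y$.}
For $q\in B(y,\sigma_n)$ we have $z(q)\in\cW^{cs}(y,C\sigma_n)$. Let $E_n$ be the set of $z$ in this
disk such that $J^1_n(z)$ misses $X$. Since $H_{y,x}$ is Lipschitz, $|t(z)|=O(\sigma_n)$ for these $z$.
So these juliennes lie in $U^K_n\cap B(y,K\sigma_n)\setminus X$ for a suitable $K$, which gives
$\vol^{cs}(E_n)=o(\sigma_n^{d_s+1})$. The points of $B(y,\sigma_n)$ outside $S^u(X)$ have $z(q)\in E_n$, so
they have measure $o(\sigma_n^d)$. This suffices, because $\sigma_{n+1}/\sigma_n$ is bounded below.

\smallskip
Neither fullness nor density at $p$ changes when a set is intersected with $Z\cap B(p,\eps)$.
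Applying (i), (ii) and (iii) in turn, with these intersections, proves the lemma.
\end{proof}

\section{The continuous case: proof of Theorem \ref{t.A}}\label{s.continuous}

We keep the assumptions of Section~\ref{s.invariance}. By Proposition~\ref{p.entropy}, they hold
in Theorem~\ref{t.A} unless the disintegration is atomic.

\subsection{A continuous family of local measures}

Given a function $F$, let $[F]_r$ be the restriction of $F/(F(r)-F(-r))$ to $[-r,r]$. Call a point
$x\in M$ \emph{$r$-regular} if there is a continuous nondecreasing function $F$ on $[-r,r]$, vanishing
at $0$ and nowhere else, such that for every $\eps>0$ the set
$$
\{z:\ \|[F_z]_r-F\|_\infty<\eps\}
$$
has density $1$ at $x$. The function $F$ is then unique, and we call it the \emph{limit} at $x$. In that
case $x$ is also $r'$-regular for $r'<r$, with limit $[F]_{r'}$. Measurable maps are approximately
continuous almost everywhere, so almost every $x$ is $r$-regular with limit $[F_x]_r$.

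\begin{lemma}\label{l.transport}
Let $x$ be $r$-regular with limit $F$, where $r\le r_1$. Then every $y\in\cW^*(x,\delta_1)$,
$*\in\{s,u\}$, is $r/2$-regular, with limit $[F\circ H_{y,x}]_{r/2}$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l.density}, with $Z$ from Proposition~\ref{p.ae} and $A$ the set displayed above.
For each resulting sequence, let $H$ be the composition of the three holonomies from $q_3$ back to $q_0$. It maps
$[-r/2,r/2]$ into $[-r,r]$, and Proposition~\ref{p.ae} gives $[F_{q_3}]_{r/2}=[F_{q_0}\circ H]_{r/2}$.
As $\eps\to0$, the map $H$ tends uniformly to $H_{y,x}$ and $[F_{q_0}]_r$ tends uniformly to $F$.
\end{proof}

Fix an $r_1$-regular point $x_0$ with limit $F$. There is $k$ such that every point can be reached from
$x_0$ by a path of $k$ alternately stable and unstable legs, each of length between $0$ and $\delta_1$.
Indeed, by Baire's theorem the compact set reached with some fixed number of legs has interior. By
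accessibility and continuity of the foliations, each point has a neighborhood whose points are joined to
this interior by a bounded number of legs. Finitely many such neighborhoods cover $M$.

Let $\Gamma$ be the compact space of these $k$-legged paths, and put $r=2^{-k}r_1$. For
$\gamma\in\Gamma$, let $H_\gamma$ be the composed holonomy from the endpoint of $\gamma$ back to $x_0$.
By Lemma~\ref{l.transport}, every point $y$ is $r$-regular, with limit
\begin{equation}\label{e.limit}
\hF_y=[F\circ H_\gamma]_r\quad\text{for any $\gamma\in\Gamma$ ending at $y$.}
\end{equation}
The map $\gamma\mapsto H_\gamma\in C^1[-r,r]$ is continuous, and the endpoint map $\Gamma\to M$ is a
quotient map. So $y\mapsto\hF_y$ is continuous.

\subsection{Absolute continuity}

By (M1) and (M2), for almost every $x$ and $\mu_x$-almost every $t$,
\begin{equation}\label{e.center}
\hF_{\theta_tx}=[F_x(t+\cdot)-F_x(t)]_r .
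\end{equation}
By continuity this holds for all $t\in\supp\mu_x$. The left side vanishes only at $0$, so no point of
$\supp\mu_x$ is the endpoint of a gap. Therefore $\supp\mu_x=\RR$, and \eqref{e.center} holds for all $t$.

The monotone function $F_x$ has a finite derivative at some $t$. By \eqref{e.center} and
\eqref{e.limit}, $F$ is differentiable at $0$, and hence so is every $\hF_y$. Moreover
$$
\Delta(y):=\hF'_y(0)=\frac{F'(0)\,H'_\gamma(0)}{F(H_\gamma(r))-F(H_\gamma(-r))}
$$
is a continuous function of $y$, which is either identically zero or everywhere positive. Using
\eqref{e.center} again,
$$
F'_x(t)=\big(F_x(t+r)-F_x(t-r)\big)\,\Delta(\theta_tx)\quad\text{for every }t .
$$
Since $F_x$ is not constant, $\Delta$ is positive. Thus $\mu_x$ has a positive continuous density, and
the disintegration is Lebesgue.

It remains to extend the densities to all leaves. For $|t|,|s|\le r/2$ and almost every $x$,
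equation \eqref{e.center} gives $\hF_x(t+s)-\hF_x(t)=\kappa(x,t)\hF_{\theta_tx}(s)$, where
$$
\kappa(x,t)=\frac{\hF_x(t+r/2)-\hF_x(t-r/2)}{\hF_{\theta_tx}(r/2)-\hF_{\theta_tx}(-r/2)} .
$$
This function is positive and continuous on $M\times[-r/2,r/2]$, so the identity holds for every $x$. Hence
$$
\rho(x,t)=\hF'_x(t)/\hF'_x(0)=\kappa(x,t)\Delta(\theta_tx)/\Delta(x)
$$
is positive and continuous, and $\rho(x,t+s)=\rho(x,t)\rho(\theta_tx,s)$ for small $s$ and $t$. It
extends uniquely to a continuous multiplicative cocycle on $M\times\RR$. The measures $\rho(x,t)\,dt$ are
the required family. They are proportional to $\mu_x$ for almost every $x$, by \eqref{e.center}. They
are $f$-invariant up to a factor, by (M3) and continuity. By Lemma~\ref{l.transport}, every holonomy
preserves them up to a factor near each point of its domain, and hence on any arc where it is defined.

Finally, differentiating \eqref{e.equiv} at $t=0$ gives $F'_x(0)=c_1(x)a(x)F'_{fx}(0)$, where $F'_x(0)$ is
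bounded away from $0$ and $\infty$. So the center exponent equals $h^c=0$. This completes the proof of
Theorem~\ref{t.A}. \qed

\section{Rigidity in dimension three}\label{s.three}

Say that the center foliation is \emph{of Anosov type} if some homeomorphism takes the orbit foliation
of an Anosov flow to $\cW^c$, and takes its weak stable and weak unstable foliations to $\cW^{cs}$ and
$\cW^{cu}$. Such a foliation satisfies (c). We quote three results.

\begin{theorem}[Fenley, Potrie \cite{FP,FPacc}]\label{t.FP}
Let $f$ be a volume-preserving partially hyperbolic diffeomorphism of a closed $3$-manifold whose
fundamental group is not virtually solvable. Then $f$ is accessible. If $f$ is dynamically coherent,
then its center foliation is of Anosov type, at least on a finite cover where the invariant bundles are orientable.
\end{theorem}

The second assertion is the coherent case of the classification in \cite{FP}. It is proved there that
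$f$ is a collapsed Anosov flow in the strongest of the senses of \cite{BFP}, and that its invariant
branching foliations are unique. When these are true foliations, no center leaves are collapsed. The
Anosov flow is transitive, so it can be taken smooth by \cite{Sh}.

\begin{theorem}[Bonatti, Wilkinson {\cite[Theorem~2]{BoWi}}]\label{t.BoWi}
Let $f$ be a transitive, dynamically coherent partially hyperbolic diffeomorphism of a closed $3$-manifold.
Suppose that there is a closed periodic center leaf $\gamma$ such that every center leaf in $\cW^s_\loc(\gamma)$ is
periodic. Then some iterate of $f$ moves every point a uniformly bounded distance along its own center leaf.
\end{theorem}

\begin{theorem}[Avila, Viana, Wilkinson \cite{AVW2}]\label{t.AVW}
Let $f$ be a $C^\infty$, volume-preserving, accessible, dynamically coherent partially hyperbolic
diffeomorphism of a closed $3$-manifold. Suppose that $f$ moves every point a uniformly bounded distance along
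its own center leaf, and that $m$ has Lebesgue disintegration along $\cW^c$. Then $f$ is the time-one map of
an $m$-preserving $C^\infty$ Anosov flow.
\end{theorem}

The missing link is the following statement. It plays the role, for a center foliation that is not known to be
smooth, of the fact that smooth self orbit equivalences have finite order modulo the flow \cite{BFP}.

\begin{proposition}\label{p.fixing}
Let $f$ be as in Theorem~\ref{t.A}, with $\dim M=3$. Suppose that $\cW^c$ is of Anosov type and that
$m$ has Lebesgue disintegration along it. Then some iterate of $f$ moves every point a uniformly bounded
distance along its own center leaf.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t.B}]
Lift an iterate of $f$ to the cover in Theorem~\ref{t.FP}. By Theorem~\ref{t.A}(c), the disintegration is
atomic or Lebesgue. In the second case Proposition~\ref{p.fixing} applies. Its conclusion descends to $M$,
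and Theorem~\ref{t.AVW} finishes the proof.
\end{proof}

We now prove Proposition~\ref{p.fixing}. We may assume that all three bundles are oriented and that $f$
preserves the orientations. We orient $E^c$ so that $\cW^{cu}$ is the weak unstable foliation of $\theta$.

\subsection{Center holonomy is affine}

Integrating the density \eqref{e.udensity} gives a coordinate on $\cW^u(x)$ that vanishes at $x$, has
derivative $1$ there, and depends continuously on $x$. In these coordinates $f$ is linear, with slope
$J^u(x)$. We use the analogous coordinates on stable leaves.

\begin{lemma}\label{l.affine}
The center holonomy from $\cW^u_\loc(x)$ to $\cW^u(\theta_tx)$ is linear in these coordinates. The same is
true for stable leaves.
\end{lemma}

\begin{proof}
Take a box filled with $cu$-plaques, each of which is the product of an unstable arc and a center arc.
By Theorem~\ref{t.A}, the normalized center conditional measures within one $cu$-plaque correspond to each
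other under unstable holonomy. So the conditional measure of $m$ on almost every $cu$-plaque is a product.
Disintegrating it in the other direction shows that center holonomy preserves the normalized unstable conditional
measures, for a dense set of pairs of unstable arcs in a dense set of $cu$-plaques. Since the densities
\eqref{e.udensity} are continuous, this holds for all pairs. Long holonomies are compositions of short ones.
\end{proof}

For a center arc $I$ from $x$ to $z$, let $\tau(I)$ be the logarithm of the slope of the center holonomy
from $\cW^u_\loc(x)$ to $\cW^u(z)$ along $I$. This quantity is additive and depends continuously on $I$.
Writing $\phi=\log J^u$, we have
\begin{equation}\label{e.tau}
\tau(fI)=\tau(I)+\phi(z)-\phi(x).
\end{equation}
Distinct nearby orbits of $\theta$ in a $cu$-plaque separate in the future. By Lemma~\ref{l.affine}, $\tau$ is therefore
unbounded above on the positive arcs issuing from any given point. By compactness, there are $\kappa,C>0$ such
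that every positively oriented arc satisfies
\begin{equation}\label{e.linear}
\tau(I)\ge\kappa\operatorname{length}(I)-C .
\end{equation}
For a closed leaf $\gamma$, equations \eqref{e.tau} and \eqref{e.linear} give
$$
\kappa\operatorname{length}(f^n\gamma)\le\tau(f^n\gamma)+C=\tau(\gamma)+C .
$$
Only finitely many closed leaves have length below a given bound. Hence \emph{every closed center leaf is periodic
under $f$.}

\subsection{Homoclinic leaves are periodic}

Every Anosov flow has a closed orbit with a homoclinic orbit. Let $\gamma$ be such a closed center leaf,
and replace $f$ by an iterate that fixes it. Take $p\in\gamma$, and denote by $|\cdot|$ the absolute value of the
coordinates on $\cW^u_\loc(p)$ and $\cW^s_\loc(p)$.

Let $P$ be the center holonomy once around $\gamma$. Let $Q$ be $f$ followed by the center holonomy along a
fixed arc $I_0\subset\gamma$ from $f(p)$ to $p$. By Lemma~\ref{l.affine}, both maps are linear near $p$ on
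$\cW^u(p)$ and on $\cW^s(p)$. Write the two slopes of $P$ as $e^{\tau_u}$ and $e^{-\tau_s}$, where $\tau_u=\tau(\gamma)$ and
$\tau_s$ are positive. Write the two slopes of $Q$ as $e^{\alpha_u}$ and $e^{\alpha_s}$.

A leaf $\ell\neq\gamma$ homoclinic to $\gamma$ meets $\cW^u_\loc(p)$ in a single $P$-orbit, and meets
$\cW^s_\loc(p)$ in a single $P$-orbit. For $y$ in the first orbit and $w$ in the second, let $[y,w]\subset\ell$ be
the arc from $y$ to $w$. If the local leaves are small, this arc is positively oriented; otherwise all of
$\ell$ would stay close to $\gamma$, contradicting expansivity. Define
$$
\Theta(y,w)=\tau([y,w])+\log|y|+\frac{\tau_u}{\tau_s}\log|w| .
$$

\begin{lemma}\label{l.theta}
As $y$ and $w$ tend to $p$, the quantity $\Theta(y,w)$ converges to a limit $\Theta(\ell)$. The difference
$|\Theta(y,w)-\Theta(\ell)|$ is bounded independently of $\ell$, $y$ and $w$. Moreover,
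$$
\Theta(f\ell)=\Theta(\ell)+\alpha_u+\frac{\tau_u}{\tau_s}\alpha_s .
$$
\end{lemma}

\begin{proof}
Let $j\ge1$ and $I=[w,P^jw]$. Replacing $w$ by $P^jw$ changes $\Theta$ by $\tau(I)-j\tau_u$. The arc $I$ is one side of an
$s$-strip over $\gamma$ traversed $j$ times. The strip is contracted by $f^n$ and $\gamma$ is fixed, so
$\tau(f^nI)\to j\tau_u$ as $n\to\infty$. By \eqref{e.tau},
$$
j\tau_u-\tau(I)=\sum_{n\ge0}\big(\phi(f^nP^jw)-\phi(f^nw)\big).
$$
Both $w$ and $P^jw$ lie in $\cW^s_\loc(p)$. So the sum is $O(|w|^\beta)$, uniformly in $j$, where $\beta$ is a H\"older exponent
of $\phi$. Using $f^{-n}$ in the same way, replacing $y$ by $P^{-j}y$ changes $\Theta$ by $O(|y|^\beta)$. This proves the
first two assertions.

The arc $[Qy,Qw]\subset f\ell$ is obtained from $f[y,w]$ by adding the arc $[fw,Qw]$ and removing the arc
$[fy,Qy]$. Both of these arcs converge to $I_0$ as $y,w\to p$. Together with \eqref{e.tau}, this gives
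$\tau([Qy,Qw])-\tau([y,w])\to0$, and the last assertion follows.
\end{proof}

For each $R$, only finitely many homoclinic leaves satisfy $\Theta(\ell)\le R$. To see this, choose $y$ and $w$ in
fixed compact fundamental domains for $P$. By Lemma~\ref{l.theta} and \eqref{e.linear}, the length of $[y,w]$
is bounded. If there were infinitely many such arcs, two of them would be arbitrarily close, and would form a thin
$u$-strip. Their final endpoints lie in one $cs$-plaque, so the strip would have width zero. The two arcs would then coincide.

Now fix a homoclinic leaf $\ell$. By Lemma~\ref{l.theta}, $\Theta(f^n\ell)\le\Theta(\ell)$ either for all $n\ge0$ or for all
$n\le0$. Hence $f^k\ell=\ell$ for some $k\ge1$. For $w\in\ell\cap\cW^s_\loc(p)$ close to $p$, this means that
$Q^kw=P^jw$ for some $j\in\ZZ$. Both maps are linear, so $Q^k=P^j$ on a neighborhood of $p$ in $\cW^s(p)$.
Thus $f^k$ fixes every center leaf in $\cW^s_\loc(\gamma)$. Since $f$ is ergodic, it is transitive, and
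Theorem~\ref{t.BoWi} completes the proof of Proposition~\ref{p.fixing}. \qed

\section{Failure of smoothness in higher dimension}\label{s.higher}

We prove Theorem~\ref{t.C}. Here $\cW^u$ and $\cW^{cu}$ denote the strong and weak unstable foliations of the
geodesic flow $\varphi_t$. We use that they are $C^\infty$, and that $d_u=\dim\cW^u\ge2$. The second fact allows
us to move points inside unstable leaves, in a small ball, without changing the volume.

\subsection{The perturbation}

Fix a closed orbit $\gamma$ of $\varphi$, and take $t_0$ close to $1$ and commensurable with its period. All points of
$\gamma$ have the same period $k_0$ under $\varphi_{t_0}$. Choose $p,p'\in\gamma$ in different $\varphi_{t_0}$-orbits, and let
$A=D\varphi_{k_0t_0}\mid E^u_p$.

Near $p$, choose smooth coordinates $(u,v)$ centered at $p$ in which the unstable plaques are $\{v=\text{const}\}$
and $\gamma\subset\{u=0\}$. Replacing the first coordinate by the integral of the density of $m$ in that direction, we may
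assume that $m=du\,dv$. We take the chart so small that it contains no other point of the
$\varphi_{t_0}$-orbits of $p$ and $p'$.

Let $B$ be a traceless $d_u\times d_u$ matrix. There is a divergence-free vector field $Y_B(u)$, with small support and
depending linearly on $B$, that equals $Bu$ near $0$. To construct it, contract $du$ with $Bu$, take a primitive of this
closed form, and cut off the primitive. Let $\chi$ be a bump function with $\chi(0)=1$, and let $g$ be the time-one map of
the field $(\chi(v)Y_B(u),0)$. Then $g$ preserves $m$ and every unstable plaque, and it fixes $\gamma$ pointwise. Put
$$
f=\varphi_{t_0}\circ g .
$$
If $t_0$ is close to $1$ and then $B$ is small, $f$ is as $C^\infty$-close to $\varphi_1$ as we wish. In particular it is partially
hyperbolic and dynamically coherent \cite{HPS}. Its unstable and center-unstable foliations are still $\cW^u$ and
$\cW^{cu}$.

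The derivative of $f^{k_0}$ along $E^u$ is $Ae^B$ at $p$, and is conjugate to $A$ at $p'$. We choose $B$ so that
\begin{equation}\label{e.trace}
\tr\big((Ae^B)^k\big)\ne\tr(A^k)\quad\text{for every }k\ge1 .
\end{equation}
This is possible with $B$ arbitrarily small. Indeed, as $d_u\ge2$, the function $X\mapsto\tr X^k$ is unbounded on the
connected analytic manifold $\{\det X=\det A\}$. So each $k$ excludes only a null set of matrices $B$.

\subsection{The disintegration is Lebesgue}

Let $h_n=\varphi_{-nt_0}\circ f^n$. Then $h_n(x)\in\cW^u(x)$, and $d^u(h_{n+1}x,h_nx)$ decays exponentially, uniformly
in $x$. So $h_n$ converges uniformly to a continuous map $h$, with $h\circ f=\varphi_{t_0}\circ h$ and $d^u(x,hx)$
bounded. Each $h_n$ preserves $m$, so $h$ preserves $m$ and is onto. If $h(x)=h(y)$, then $d^u(f^nx,f^ny)$ is
bounded, which forces $x=y$. Thus $h$ is a volume-preserving homeomorphism.

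Let $\alpha$ be the linear form on $E^{cu}$ that vanishes on $E^u$ and equals $1$ on $\dot\varphi$. On a $cu$-plaque it is the
differential of a function whose level sets are the unstable plaques. Hence $g$ and $f$ preserve $\alpha$. It follows that the
center vector field $X$ of $f$ normalized by $\alpha(X)=1$ is $f$-invariant. Let $\psi_t$ be its flow along the center foliation of $f$.
This flow commutes with $f$.

For small $t$, the points $\psi_tz$ and $\varphi_tz$ lie in the same unstable leaf, at uniformly bounded distance.
Take $z=f^nx$ and apply $\varphi_{-nt_0}$. We find that the distance from $h_n(\psi_tx)$ to $\varphi_t(h_nx)$ tends to zero.
Therefore $h\circ\psi_t=\varphi_t\circ h$. So $f=\psi_{t_0}$, and $\psi$ preserves $m$. The conditional measures of $m$ along
the center leaves are then given by the time parameter of $\psi$, and so they are equivalent to arc length.

\subsection{There is no differentiable flow}

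Suppose that $f^k$ is the time-one map of a $C^1$ flow $\zeta_t$. Its generator is a continuous $f^k$-invariant vector field.
It has no stable or unstable component, so it equals $\kappa X$ for a continuous $f^k$-invariant function $\kappa$. Since
$f$ is conjugate to the mixing map $\varphi_{t_0}$, the function $\kappa$ is a constant, and this constant is not zero.

The curve $t\mapsto\zeta_t(p)$ consists of fixed points of $f^{kk_0}$. By normal hyperbolicity, all such fixed points near
$\gamma$ lie on $\gamma$. So the curve runs along $\gamma$ with nonzero speed, and $\zeta_t(p)=p'$ for some $t$. Then $D\zeta_t(p)$
conjugates $Df^{kk_0}(p)$ to $Df^{kk_0}(p')$. Restricting to the expanding subspaces, $(Ae^B)^k$ is conjugate to $A^k$.
This contradicts \eqref{e.trace} and proves Theorem~\ref{t.C}. \qed

\end{document}
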